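\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\f}{\mathbf}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\Low}{\mathcal L}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\im}{Im}
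\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}

\title{The extent of the localized phase of the Erd\H{o}s--R\'enyi graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenvectors of the Erd\H{o}s--R\'enyi graph $\mathbb G(N,d/N)$ outside the bulk spectrum, for $\sqrt{\log N}\log\log N\ll d\le 3\log N$. Alt, Ducatez and Knowles proved that the $N^\mu$ extreme eigenvectors are exponentially localized if $\mu<1/24$, and predicted that the optimal bound is $1/4$. We show that at most $N^{2\mu-1/2+o(1)}$ of them fail to be localized. Hence all are localized for $\mu<1/4$, and almost all for $\mu<1/2$. For $d\asymp\log N$ both thresholds are sharp: for $1/4<\mu<1/2$ there are $N^{2\mu-1/2+o(1)}$ hybridized eigenvectors, and for $\mu>1/2$ most eigenvectors are spread over at least $N^{2\mu-1-o(1)}$ vertices.

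The main ingredient is a Wegner estimate down to the scale $N^{-1/2}$ of the tunnelling amplitude. We obtain it from Fourier decay of the empirical distribution of the diagonal Green function entries.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $A$ be the adjacency matrix of the Erd\H{o}s--R\'enyi graph $\mathbb G\equiv\mathbb G(N,d/N)$ and put $H=A/\sqrt d$. We ask how the mass of an eigenvector of $H$ is distributed over the vertices. At the critical scale $d=b\log N$ the degrees stop concentrating and act as a disorder, and the answer depends on the energy.

Inside $(-2,0)\cup(0,2)$ the eigenvectors are completely delocalized \cite{ADK2,ADK3}. Outside $[-2,2]$, apart from the trivial eigenvalue $\lambda_1(H)\approx\sqrt d$, the spectrum comes from vertices of large degree \cite{ADK1,ADK2}. A vertex $x$ of degree $D_x=\alpha_xd$ with $\alpha_x>2$ produces two eigenvalues near $\pm\Lambda(\alpha_x)$, where $\Lambda(\alpha)=\alpha/\sqrt{\alpha-1}$. For $E>2$ define
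\[
\rho_b(E)=1-b(\alpha\log\alpha-\alpha+1),\qquad\text{where }\alpha>2\text{ solves }\Lambda(\alpha)=E.
\]
If $\rho_b(E)>0$, there are $N^{\rho_b(E)+o(1)}$ eigenvalues with $\abs\lambda\ge E$. This happens for some $E>2$ exactly when $b<b_*=1/(2\log2-1)$. The corresponding eigenvectors are \emph{semilocalized}: they live near the vertices of large degree, which we call \emph{centres}.

It remains to decide whether such an eigenvector lives near one centre or hybridizes over several. Localization at one centre was proved at the spectral edge in \cite{ADK4}, and for $\rho_b(E)<1/24$ in \cite{ADK5}. To our knowledge the latter is the best result so far. Two centres are typically coupled with amplitude $N^{-1/2+o(1)}$. Comparing this with the level spacing, Tarzia \cite{Tar} predicted a transition at $\rho_b=1/2$, beyond which an eigenvector occupies $N^{2\rho_b-1}$ centres. The heuristic argument of \cite[Appendix G]{ADK5} predicts that \emph{all} eigenvectors are localized for $\rho_b<1/4$, that \emph{most} are for $\rho_b<1/2$, and that some hybridize in between.

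We prove that both thresholds are correct. With $\rho=\rho_b(E)$, the eigenvectors with $\abs\lambda\ge E$ behave as follows.
\begin{center}
\begin{tabular}{ll}
\hline
$\rho<1/4$ & All are exponentially localized.\\
$1/4<\rho<1/2$ & All but $N^{2\rho-1/2+o(1)}$ are localized, and that many hybridize.\\
$\rho>1/2$ & Most satisfy $\norm{\f w}_\infty^2\le N^{1-2\rho+o(1)}$.\\
\hline
\end{tabular}
\end{center}

Two obstacles limit the method of \cite{ADK5}. First, its anticoncentration bound gives probability $s^{1/4}$ (or $s^{1/2}$ at the critical scale) for two levels to be within distance $s$, whereas the truth is of order $s$. Second, it compares the smallest spacing with the largest coupling, and these occur at different pairs of centres. We prove the linear bound, and we prove it jointly with the size of the coupling.

Let us mention some related work. Semilocalization has been extended to inhomogeneous random graphs \cite{BK}, and the quantum dynamics on $\mathbb G$ is studied in \cite{ADK6}. Delocalization through resonances was established on regular trees in \cite{AW}. The centres behave like the sites of a Rosenzweig--Porter model, for which a non-ergodic delocalized phase is known \cite{vSW,CEH}. In that model the couplings are independent of the energies, while here both are functions of the same graph.

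\paragraph{Conventions.} Quantities depend on $N$ unless they are called fixed or constant. The letters $c,C$ denote positive constants, which may depend on the fixed parameters. The symbols $O,o,\lesssim,\ll,\asymp$ refer to $N\to\infty$ and are uniform in vertices, energies and eigenvectors. ``With high probability'' means with probability $1-o(1)$. Eigenvectors have unit Euclidean norm.

\subsection{Results}

We assume throughout that
\begin{equation}\label{d_range}
\sqrt{\log N}\,\log\log N\ll d\le3\log N.
\end{equation}
Let $B_i(x)$ be the ball of radius $i$ around $x$ in $\mathbb G$. As in \cite{ADK5}, for fixed $\kappa\in(0,1)$ and $\mu\in[0,1]$ put
\[
\alpha^*(\mu)=\max\bigl\{\inf\{\alpha>0:\P(\alpha_1\ge\alpha)\le N^{\mu-1}\},\,2+\kappa\bigr\},
\]
and consider the eigenvalues with
\begin{equation}\label{window}
\lambda\ne\lambda_1(H),\qquad\abs\lambda\ge\Lambda(\alpha^*(\mu))+\kappa.
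\end{equation}

\begin{theorem}[Exponential localization]\label{thm:main}
Fix $\kappa\in(0,1)$, $\mu\in(0,1/2)$ and $\eps_0>0$. There are constants $c,C>0$ such that the following holds with high probability. In every orthonormal eigenbasis of $H$, all but at most $N^{2\mu-1/2+\eps_0}$ of the eigenvectors $\f w$ whose eigenvalue $\lambda$ satisfies \eqref{window} have a unique vertex $x$ with $\alpha_x>\alpha^*(\mu)$ and
\begin{equation}\label{loc}
\abs\lambda=\Lambda(\alpha_x)+o(1),\qquad w_x^2=\frac{\alpha_x-2}{2(\alpha_x-1)}+o(1),\qquad\norm{\f w|_{B_i(x)^c}}\le C(1-c)^i
\end{equation}
for all $0\le i\le2\log N/\log d$. In particular, if $\mu<1/4$, then with high probability \eqref{loc} holds for every eigenvector satisfying \eqref{window}.
\end{theorem}

This contains \cite[Theorem 1.1]{ADK5}, which requires $\mu<1/24$ and $i\le\frac16\log N/\log d$. The next two theorems show that the result is optimal at the critical scale.

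\begin{theorem}[Hybridization]\label{thm:hyb}
Let $d=b\log N$ with $b$ fixed. Fix $E>2$ with $\rho=\rho_b(E)\in(1/4,1/2)$, and fix $\eps_0>0$. There is a constant $c>0$ such that, with high probability, $H$ has at least $N^{2\rho-1/2-\eps_0}$ simple eigenvalues in $[E,E+2/d]$ whose eigenvector satisfies $\min\{\abs{w_x},\abs{w_y}\}\ge c$ for two vertices $x,y$ at distance at least $(\log d)^2$.
\end{theorem}

\begin{theorem}[Partial delocalization]\label{thm:deloc}
Let $d\asymp\log N$. Fix $\kappa\in(0,1)$, $\beta\in(1/2,1)$ and $\eps_0>0$. With high probability, at most $N^{\beta+\eps_0}$ eigenvalues $\lambda\ne\lambda_1(H)$ with $\abs\lambda\ge2+\kappa$, counted with multiplicity, have an eigenvector with $\norm{\f w}_\infty^2>N^{1-2\beta}$.
\end{theorem}

\begin{corollary}[Phase diagram]\label{cor}
Let $d=b\log N$ with $b$ fixed. Fix $E>2$ with $\rho=\rho_b(E)>0$, and fix $\eps_0>0$. With high probability, the vectors of any orthonormal eigenbasis with $\lambda\neq\lambda_1(H)$ and $\abs\lambda\ge E$ have the following properties.
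\begin{enumerate}
\item If $\rho<1/4$, all of them satisfy \eqref{loc}.
\item If $1/4<\rho<1/2$, the number that violate \eqref{loc} lies between $N^{2\rho-1/2-\eps_0}$ and $N^{2\rho-1/2+\eps_0}$.
\item If $\rho>1/2$, all but a fraction $N^{-c}$ satisfy $\norm{\f w}_\infty^2\le N^{1-2\rho+\eps_0}$.
\end{enumerate}
\end{corollary}

\begin{remark}[Mobility edge]
We have $\rho_b(2+)=1-b/b_*$. Hence, together with \cite{ADK3}, the mobility edge at $\pm2$ found in \cite{ADK5} for $\frac{23}{24}b_*<b<b_*$ persists for $\frac34b_*<b<b_*$. For $b<\frac34b_*$ there are eigenvectors outside the bulk that are not localized. For $b<b_*/2$, typical eigenvectors pass from localized to non-ergodic delocalized at the energy where $\rho_b=1/2$.
\end{remark}

\begin{remark}[What is not proved]
We do not treat the borderline values $\rho=1/4$ and $\rho=1/2$, and we make no claim of optimality for $d\ll\log N$. The exponent in (iii) is the one predicted in \cite{Tar}, but we prove only the upper bound. The known lower bound is $\norm{\f w}_\infty^2\ge N^{-\rho-o(1)}$ \cite{ADK2}.
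\end{remark}

\paragraph{Structure of the paper.} Section \ref{sec:main} states three propositions, deduces Theorem \ref{thm:main} from them, and sketches the argument. After the preliminaries of Section \ref{sec:prel}, these propositions are proved in Sections \ref{sec:fourier}--\ref{sec:decay}. Section \ref{sec:spread} bounds the tails of eigenvectors from below. This bound is used to prove Theorems \ref{thm:hyb} and \ref{thm:deloc} in Sections \ref{sec:hyb} and \ref{sec:deloc}.

\section{Proof of main results}\label{sec:main}

\subsection{Basic notations}

We write $\f 1_x$ for the standard basis vectors, $\f e=N^{-1/2}\sum_x\f 1_x$, and $\f h_x=H\f 1_x$. For $U\subset[N]$, the vector $\f w|_U$ and the matrix $B|_U$ are obtained by setting the entries with an index outside $U$ to zero, and $B^{(U)}=B|_{U^c}$. The trace norm is $\norm B_1$. We often use the bounds
\[
\sum_v\abs{B_{vv}}\le\norm B_1\le\rank(B)\norm B,
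\]
and the fact that two resolvents at the same point differ by a matrix of rank at most the rank of the difference of the underlying matrices.

\subsection{Exponential localization -- proof of Theorem \ref{thm:main}}\label{sec:setup}

Fix $\kappa,\vartheta\in(0,1)$, $\mu'\in(0,1/2)$ and a small $\eps>0$. Define
\begin{gather*}
\V=\{x:\alpha_x\ge\alpha^*(\mu')\},\qquad\Lambda_0=\Lambda(\alpha^*(\mu')),\qquad\Lambda_1=(1+\vartheta)\Lambda_0,\\
J=\bigl\{z\in\R:(1+2\vartheta)\Lambda_0\le\abs z\le\sqrt d/2\bigr\},\qquad q=\frac{1+\vartheta}{1+2\vartheta},\qquad L=\frac2{1-q},\qquad T=N^{1/2-\eps}.
\end{gather*}
With high probability, $X=(H-\sqrt d\,\f e\f e^*)^{(\V)}$ has norm at most $\Lambda_1$ (Section \ref{sec:prel}). For $z\in J$ the matrix $M(z)=(1-X/z)^{-1}$ then has its spectrum in $[1/2,L]$. Put
\[
\gamma_v(z)=M(z)_{vv},\qquad\nu_z=\frac1{\abs{\V^c}}\sum_{v\notin\V}\delta_{\gamma_v(z)},\qquad\wh\nu_z(t)=\int\ee^{\ii t\gamma}\,\nu_z(\mathrm d\gamma).
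\]

\begin{proposition}[Fourier decay]\label{prop:fourier}
There is a constant $c>0$ such that, with high probability, for all $z\in J$,
\begin{equation}\label{decay}
\abs{\wh\nu_z(t)}\le\abs t^{-1}+\ee^{-cd}\qquad(d^{10}\le\abs t\le T).
\end{equation}
If $d\asymp\log N$ and $\abs z\lesssim1$, then moreover
\begin{equation}\label{decay2}
\abs{\wh\nu_z(t)}\le1-cd^{-1/5}\qquad(d^{3/5}\le\abs t\le T).
\end{equation}
\end{proposition}

For $x\in\V$ let $P_x$ be the spectral projection of $H^{(x)}$ onto $\R\setminus[-\Lambda_1,\Lambda_1]$. We call an eigenvector $\f w$ of $H$ \emph{attached to $x$} if
\[
\norm{P_x\f w}\le N^{-\eps/2}\qquad\text{and}\qquad\norm{P_x\f h_x}\le N^{-1/4}.
\]

\begin{proposition}[Resonances are rare]\label{prop:res}
With high probability, every orthonormal eigenbasis of $H$ contains at most $N^{2\mu'-1/2+3\eps}$ vectors that have their eigenvalue in $J$ and are attached to no vertex of $\V$.
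\end{proposition}

\begin{proposition}[Exponential decay]\label{prop:decay}
With high probability, every eigenvector that has its eigenvalue in $J$ and is attached to some $x\in\V$ satisfies \eqref{loc}. No other vertex of $\V$ satisfies \eqref{loc} for this eigenvector.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\mu'\in(\mu,1/2)$ and $\eps$ with $2\mu'+3\eps\le2\mu+\eps_0$. By \cite[Corollary A.3]{ADK5}, the ratio $\Lambda(\alpha^*(\mu'))/\Lambda(\alpha^*(\mu))$ tends to $\sqrt{(1-\mu')/(1-\mu)}<1$ as $\log N/d\to\infty$. If $\log N/d$ is bounded, then so is $\Lambda_0$, and $\Lambda_0\le\Lambda(\alpha^*(\mu))$. Hence there is a constant $\vartheta$ with $(1+2\vartheta)\Lambda_0\le\Lambda(\alpha^*(\mu))+\kappa$.

The nontrivial eigenvalues are $o(\sqrt d)$ (Section \ref{sec:prel}), so \eqref{window} implies $\lambda\in J$. Now apply Propositions \ref{prop:res} and \ref{prop:decay}. The inequality $\alpha_x>\alpha^*(\mu)$ follows from $\abs\lambda=\Lambda(\alpha_x)+o(1)$. For $\mu<1/4$, choose $\eps_0<1/2-2\mu$ and note that every eigenvector belongs to some orthonormal eigenbasis.
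\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite[Theorem 1.7]{ADK2} and the degree counts in \cite[Appendix B]{ADK5}, there are $N^{\rho+o(1)}$ such eigenvectors. If $\mu>\rho$ and $\kappa$ is small, then $\Lambda(\alpha^*(\mu))+\kappa\le E$ for large $N$. Theorem \ref{thm:main} with $\mu$ close to $\rho$ therefore gives (i) and the upper bound in (ii). The eigenvectors of Theorem \ref{thm:hyb} violate \eqref{loc}, which gives the lower bound. For (iii), use Theorem \ref{thm:deloc} with $\beta$ slightly below $\rho$.
\end{proof}

\subsection{Sketch of the proof}

From \cite{ADK5} we take two ideas: removing the centres creates a spectral gap, and a random neighbourhood has overlap about $N^{-1/2}$ with any fixed unit vector. We also share with \cite{ADK5} the plan of improving anticoncentration scale by scale, but we implement it differently.

The energy of a centre is governed by the sum of the $\gamma_v$ over its neighbours, which are nearly independent samples from $\nu_z$. The measure $\nu_z$ solves the cavity equation of \cite{AAT} with accuracy $N^{-1/2+o(1)}$. That equation consists of a convolution, which amplifies Fourier decay, and a smooth change of variables, which moves the decay to higher frequencies. Iterating it gives Proposition \ref{prop:fourier}. No tree neighbourhood is explored, so cycles cause no difficulty.

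We then remove one centre $x$ at a time, in the spirit of the rank-one theory of Simon and Wolff \cite{SW}. The matrix $H^{(x)}$ has at most $N^{\mu'+o(1)}$ outlying eigenvectors, and we need no information on their shape. Each of them resonates with $x$ with probability at most about $N^{-1/2}$. Summing over them and over $x$ gives the exponent $2\mu'-1/2$.

The converse results need a lower bound on the couplings. We derive it from unique-neighbour expansion, a known tool for showing that near-kernel vectors of sparse matrices are spread \cite{BR,LV,GMM,SSS}. Our version allows vertices of low degree and controls every scale of the tail.

\section{Preliminaries}\label{sec:prel}

\subsection{Properties of the graph and its spectrum}

Put $r=\lceil(\log d)^2\rceil$. We use the following results of \cite{ADK5}, which rest on \cite{ADK1,ADK2}. They are, in order, its Proposition 3.1(i) with the norm bound of Section 5.4, its Lemma C.1, and its Proposition 3.4(iii).

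\begin{proposition}\label{prop:known}
With high probability the following holds.
\begin{enumerate}
\item $\max_xD_x\le10\log N$ and $\norm{H-\E H}\lesssim\sqrt{\log N/d}$.
\item $\norm{(H-\E H)^{(\{x:\alpha_x\ge\alpha^*(\mu)\})}}\le\Lambda(\alpha^*(\mu))+o(1)$ for all $\mu\in[0,1]$.
\item Each $x\in\V$ has a unit vector $\f v(x)$ with nonnegative entries, supported in $B_{r-1}(x)$, such that $\norm{(H-\Lambda(\alpha_x))\f v(x)}=o(1)$ and $v(x)_x^2=\frac{\alpha_x-2}{2(\alpha_x-1)}+o(1)$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:graph}
With high probability, at most $N^{\mu'+o(1)}$ vertices have degree at least $\alpha^*(\mu')d-2$, and the balls $B_r(x)$, $x\in\V$, are disjoint and induce trees.
\end{lemma}

\begin{proof}
Write $\alpha^*=\alpha^*(\mu')$. By definition $\P(D_1>\alpha^*d)\le N^{\mu'-1}$. Since $\alpha^*d\le10\log N$, the ratios of consecutive binomial weights near $\alpha^*d$ are at most $\log N$. Thus $p_*=\P(D_1\ge\alpha^*d-2)\le N^{\mu'-1+o(1)}$, and Markov's inequality gives the first claim.

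If two balls meet, a geodesic of length $\ell\le2r$ joins their centres, and both endpoints have at least $\alpha^*d-1$ neighbours off it. The expected number of such paths is at most $\sum_\ell Nd^\ell p_*^2=o(1)$.

If $B_r(x)$ contains a cycle, take an edge outside a breadth-first tree, together with the two tree paths from $x$ to its ends. This subgraph has $\ell\le2r+1$ vertices and $\ell$ edges, and $x$ has at least $\alpha^*d-2$ neighbours off it. The expected number of these is $O(\sum_\ell\ell d^\ell p_*)=o(1)$.
\end{proof}

We record some consequences, valid on these events. Since $\E H=\sqrt d\,\f e\f e^*-\sqrt d/N$, we have $\norm X\le\Lambda_0+o(1)$ and $\norm H\le2\sqrt d$. By interlacing, the nontrivial eigenvalues of $H$ are $O(\sqrt{\log N/d})$.

The matrix $H^{(\V)}$ is a positive rank-one perturbation of $X$. It has one eigenvalue $(1+o(1))\sqrt d$, and all others lie in $[-\Lambda_1,\Lambda_1]$. Hence
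\begin{equation}\label{G}
G(z)=(z-H^{(\V)})^{-1}\quad\text{satisfies}\quad\norm{zG(z)}\le L\qquad(z\in J).
\end{equation}
An eigenvector with eigenvalue $\lambda\in J$ satisfies $\f w|_{\V^c}=G(\lambda)\bigl(H(\f w|_\V)\bigr)|_{\V^c}$. Therefore
\begin{equation}\label{mass}
\norm{\f w|_\V}^2\gtrsim1/d.
\end{equation}

Finally, let $K=H^{(U)}$ with $U\subset\V$, let $P$ be its spectral projection onto $\R\setminus[-\Lambda_1,\Lambda_1]$, and put $\wt K=(1-P)K$. Interlacing gives $\rank P\le2\abs\V+1$, and $\rank(K-H^{(\V)})\le2\abs\V$. Thus
\begin{equation}\label{rank}
\norm{\wt K}\le\Lambda_1,\qquad\rank P+\rank(\wt K-X)+\rank(\wt K-H^{(\V)})\le N^{\mu'+o(1)}.
\end{equation}

\subsection{Resampling the neighbours of the centres}

Let $\mathcal F$ be the $\sigma$-algebra generated by $\V$, $(D_x)_{x\in\V}$, $H|_\V$ and $H^{(\V)}$. Given $\mathcal F$, define a law $\Q$ as follows. For each $x\in\V$ draw a list $v_1,\dots,v_{D_x}$, all entries of all lists being independent and uniform on $\V^c$. Then let the row and column $x$ of $H$ be $\f h_x=d^{-1/2}\sum_i\f 1_{v_i}$.

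\begin{lemma}\label{lem:Q}
On an $\mathcal F$-measurable event of high probability, the laws of $H$ under $\Q$ and under $\P(\,\cdot\,|\,\mathcal F)$ have total variation distance $o(1)$.
\end{lemma}

\begin{proof}
We may assume $H|_\V=0$. All graphs compatible with $\mathcal F$ have the same number of edges, so they are equally likely. Hence $\P(\,\cdot\,|\,\mathcal F)$ is $\Q$ conditioned on the event that no list has a repetition and no vertex of $\V^c$ reaches degree $\alpha^*(\mu')d$. This event occurs if all $N^{\mu'+o(1)}$ draws are distinct and avoid the vertices with at least $\alpha^*(\mu')d-1$ neighbours in $\V^c$. By Lemma \ref{lem:graph}, its probability is at least $1-N^{2\mu'-1+o(1)}$.
\end{proof}

Whenever we use $\Q$, we fix a realization of $\mathcal F$ on which the $\mathcal F$-measurable conclusions of this section and of Proposition \ref{prop:fourier} hold. Then \eqref{rank} holds for every choice of the lists.

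\section{Fourier decay -- proof of Proposition \ref{prop:fourier}}\label{sec:fourier}

\subsection{The cavity equation}

For $z\in J$ put $\omega=dz^2$, so that $4d\le\omega\le d^2/4$. Fix a smooth function $F$ on $\R$ that equals $1/(1-y)$ on $[0,1-1/(2L)]$ and whose derivative lies between two positive constants. Given the graph, let $S$ be the sum of $\mathcal P$ independent samples from $\nu_z$, where $\mathcal P$ is Poisson with mean $d$. Write $\E'$ for the expectation over this additional randomness.

\begin{lemma}\label{lem:cavity}
With high probability, $\abs{\wh\nu_z(t)-\E'\ee^{\ii tF(S/\omega)}}\le N^{-\eps/13}$ for all $z\in J$ and $\abs t\le T$.
\end{lemma}

\begin{proof}
Let $U$ be a uniformly random set of $n=\lceil N^{\eps/4}\rceil$ vertices, independent of $\mathbb G$. Let $\V'$ be the set of vertices in $U^c$ with at least $\alpha^*(\mu')d$ neighbours in $U^c$, and put $X'=(H-\sqrt d\,\f e\f e^*)^{(U\cup\V')}$. Note that $X'$ is a function of $(U,H^{(U)})$.

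With high probability, no vertex of $U$ lies in $\V$ or is adjacent to it, and no two vertices of $U$ are adjacent or share a neighbour. In that case $\V'=\V$ and $X'=X^{(U)}$, so $\norm{X'}\le\Lambda_1$.

Condition on $(U,H^{(U)})$ with $\norm{X'}\le\Lambda_1$. Put $M'(z)=(1-X'/z)^{-1}$ and $m_{vw}=\sup_{z\in J}\abs{M'(z)_{vw}}$. The Neumann series and Minkowski's inequality give $(\sum_wm_{vw}^2)^{1/2}\le\sum_kq^k\le L$. Hence
\[
\sum_{u,u'\in U}\ \sum_{v\ne w\in U^c}A_{uv}A_{u'w}\,m_{vw}
\]
has conditional expectation at most $Ln^2d^2N^{-1/2}$. With high probability it is at most $n^3N^{-1/2}$.

The $U\times U$ block of $X$ has norm $\sqrt d\,n/N$, and its $U^c\times U$ block differs from that of $H$ by at most $\sqrt{dn/N}$ in norm. By Schur's complement formula, the inverse of the $U\times U$ block of $M(z)$ therefore equals
\[
\operatorname{diag}(1-S_u/\omega)_{u\in U}+O(n^3N^{-1/2}),\qquad S_u=\sum_{v\notin U\cup\V'}A_{uv}M'(z)_{vv},
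\]
in operator norm and for all $z\in J$. This inverse has its spectrum in $[1/L,2]$. Hence $0\le S_u/\omega\le1-1/(2L)$, and
\begin{equation}\label{schur}
\gamma_u(z)=F(S_u/\omega)+O(n^3N^{-1/2})\qquad(u\in U,\ z\in J).
\end{equation}

We now apply Hoeffding's inequality twice. Given the graph, $U$ is a sample without replacement, so $n^{-1}\sum_{u\in U}\ee^{\ii t\gamma_u(z)}=\wh\nu_z(t)+O(n^{-1/3})$. Given $(U,H^{(U)})$, the $S_u$ are i.i.d., so $n^{-1}\sum_u\ee^{\ii tF(S_u/\omega)}$ is within $O(n^{-1/3})$ of its conditional mean. Each statement fails with probability $O(\ee^{-cn^{1/3}})$. Both sides are Lipschitz in $(z,t)$ with constants polynomial in $N$, so a net makes the statements uniform.

The conditional law of $S_u$ is within total variation distance $d^2/N$ of the compound Poisson law with intensity $\frac dN\sum_{v\notin U\cup\V'}\delta_{M'(z)_{vv}}$. Since $\rank(X-X')\le2n$, we have $\sum_v\abs{M'(z)_{vv}-\gamma_v(z)}\lesssim n$. Thus the conditional mean equals $\E'\ee^{\ii tF(S/\omega)}+O(d(Tn+\abs\V+d)/N)$. The lemma follows from \eqref{schur}, because $Tn^3N^{-1/2}\lesssim N^{-\eps/4}$.
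\end{proof}

\subsection{Induction on the frequency}

\begin{proof}[Proof of Proposition \ref{prop:fourier}]
The argument is deterministic given Lemma \ref{lem:cavity}. Write $\nu=\nu_z$ and let $1\le t\le T$. Fix a smooth compactly supported $\chi$ equal to $1$ on $[0,L]$, and write
\[
\chi(y)\ee^{\ii tF(y)}=\int a_t(\xi)\ee^{\ii\xi y}\,\mathrm d\xi.
\]
Then $\abs{a_t}\lesssim1$. For a large constant $C_0$ and $\xi\notin[t/C_0,C_0t]$ we have $\abs{tF'-\xi}\gtrsim t+\abs\xi$, and three integrations by parts give $\abs{a_t(\xi)}\lesssim(t+\abs\xi)^{-3}$. So any real random variable $Y$ satisfies
\[
\abs{\E\chi(Y)\ee^{\ii tF(Y)}}\lesssim t\sup_{\xi\in[t/C_0,C_0t]}\abs{\E\ee^{\ii\xi Y}}+t^{-2}.
\]

We apply this to $Y=S/\omega$, first unconditionally and then conditionally on $\mathcal P\in[d/2,2d]$. In that range $\chi(Y)=1$, and $\mathcal P$ falls outside it with probability $\ee^{-cd}$. Since $d\le3\log N$, the error in Lemma \ref{lem:cavity} is also at most $\ee^{-cd}$. With $I(t)=[t/(C_0\omega),C_0t/\omega]$ and a constant $c_1>0$, we obtain
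\begin{align}
\abs{\wh\nu(t)}&\le Ct\sup_{s\in I(t)}\ee^{-d(1-\re\wh\nu(s))}+Ct^{-2}+\ee^{-c_1d},\label{R1}\\
\abs{\wh\nu(t)}&\le Ct\sup_{s\in I(t)}\abs{\wh\nu(s)}^{d/2}+Ct^{-2}+\ee^{-c_1d}.\label{R2}
\end{align}

\emph{Step 1: the first five scales.} Put
\[
p_k=\frac{(C_0\omega d^{-9/20})^k}{2L},\qquad q_k=\frac{(\omega/C_0)^k}{L}.
\]
We claim that $\abs{\wh\nu(t)}\le1/t$ on $[p_k,q_k]$ for $1\le k\le5$. As $\nu$ is supported in $[1/2,L]$, we have $1-\re\wh\nu\gtrsim1$ on $[p_0,q_0]$.

Suppose that $1-\re\wh\nu\gtrsim1$ on $[p_k,q_k]$ for some $k\le4$, and let $t\in[p_{k+1},q_{k+1}]$. Every $s\in I(t)$ lies in $[d^{-9/20}p_k,q_k]$. Since $q_k\ge2p_k$, we have $js\in[p_k,q_k]$ for some integer $j\le2d^{9/20}$. From $1-\cos(j\theta)\le j^2(1-\cos\theta)$ we get $1-\re\wh\nu(s)\gtrsim d^{-9/10}$. Now $d^{11/20}\lesssim t\le d^{10}$, so \eqref{R1} gives $\abs{\wh\nu(t)}\le1/t$. This proves the claim.

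\emph{Step 2: all higher scales.} We have $q_5/p_5\asymp d^{9/4}\gg\omega$. Suppose that $\abs{\wh\nu(s)}\le1/s+\ee^{-c_1d}$ on $[p_5,t_0]$ for some $t_0\ge q_5$. Let $t\in[t_0,2t_0]$ with $t\le T$. Then $I(t)\subset[p_5,t_0]$, and every $s\in I(t)$ is at least $\sqrt t$. Hence
\[
\sup_{s\in I(t)}\abs{\wh\nu(s)}^{d/2}\le(2t^{-1/2})^{d/2}+(2\ee^{-c_1d})^{d/2}\le t^{-3},
\]
where we used $d^2\gg\log N$. By \eqref{R2} the bound extends to $t$. Induction proves \eqref{decay}.

\emph{Step 3: the critical scale.} Here $\omega\asymp d$, so $p_k\asymp d^{11k/20}$ and $q_k\asymp d^k$. For $k\ge2$ consecutive intervals $[p_k,q_k]$ overlap. Thus $\abs{\wh\nu}\le1/2$ on $[p_1,q_1]\cup[p_2,T]$. If $t\in[q_1,p_2]$, then $jt\in[p_2,2p_2]$ for some integer $j\lesssim d^{1/10}$. The cosine inequality, applied to the difference of two independent samples, gives $1-\abs{\wh\nu(t)}^2\ge3/(4j^2)$. This proves \eqref{decay2}.
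\end{proof}

\subsection{The Wegner estimate}

\begin{lemma}\label{lem:wegner}
Let $z\in J$ satisfy \eqref{decay}, let $d\le D\le10\log N$, and let $v_1,\dots,v_D$ be independent and uniform on $\V^c$. The following bounds hold for all $y\in\R$ and $s\ge0$.
\begin{enumerate}
\item $\P\bigl(\abs{\sum_i\gamma_{v_i}(z)-y}\le s\bigr)\lesssim d^{10}(s+1/T)$.
\item If $B$ is symmetric, $\norm B\le L$ and $\norm{B-M(z)}_1\le N^{1/2}$, then
\[
\P\Bigl(\Bigl|\sum_{i,j}B_{v_iv_j}-y\Bigr|\le s\Bigm|v_1\Bigr)\le N^{o(1)}(s+1/T).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Esseen's inequality \cite{Ess} states that $\sup_y\P(\abs{Y-y}\le1/T)\lesssim T^{-1}\int_{-T}^T\abs{\E\ee^{\ii tY}}\,\mathrm dt$. Let $Y$ be a sum of at least $d/2$ independent terms whose characteristic functions satisfy a bound of the form \eqref{decay}. Then the integral is $O(d^{10}+T\ee^{-cd^2})=O(d^{10})$. This proves (i).

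For (ii), note that $\E[B_{v_iv_j}^2\,|\,v_j]\lesssim1/N$ for $i\ne j$. Call a pair $\{i,j\}\subset\{2,\dots,D\}$ \emph{large} if $\abs{B_{v_iv_j}}>1/T$. A given pair is large with probability $O(N^{-2\eps})$, independently for disjoint pairs. With $k=\lceil1/\eps\rceil$, there are $k$ disjoint large pairs with probability at most $(CD^2N^{-2\eps})^k\le1/N$.

Otherwise some set $I\ni1$ with $\abs I\le2k+1$ meets every large pair. For such a set,
\[
\sum_{i,j}B_{v_iv_j}=\sum_{i,j\in I}B_{v_iv_j}+\sum_{i\notin I}Y_i+O(D^2/T),\qquad Y_i=B_{v_iv_i}+2\sum_{j\in I}B_{v_iv_j}.
\]
Fix $I$ and condition only on $(v_j)_{j\in I}$. The $Y_i$ are then i.i.d.\ with $\E\abs{Y_i-\gamma_{v_i}(z)}\lesssim N^{-1/2}$. For $\abs t\le T$ their characteristic function is within $O(N^{-\eps})$ of $\wh\nu_z(t)$, so it satisfies \eqref{decay} with a smaller $c$. Apply the first paragraph to $\sum_{i\notin I}Y_i$, and sum over the $N^{o(1)}$ choices of $I$.
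\end{proof}

\section{Resonances -- proof of Proposition \ref{prop:res}}\label{sec:res}

We treat $J_+=J\cap(0,\infty)$. The negative half is identical. Fix $x\in\V$ and abbreviate $K=H^{(x)}$, $P=P_x$, $\f h=\f h_x$ and $\eta=N^{-1/2}$. Let $(\lambda_k,\boldsymbol\psi_k)$ be orthonormal eigenpairs of $K$ spanning the range of $P$. For $z\in J$ put
\[
\wt G(z)=(1-P)(z-\wt K)^{-1},\qquad\Delta(z)=z-\scal{\f h}{\wt G(z)\f h}.
\]
Let $\wh\lambda_k$ be the point of $J_+$ nearest to $\lambda_k$, and define
\[
c_k=\scal{\boldsymbol\psi_k}{\f h},\qquad\Delta_k=\Delta(\wh\lambda_k),\qquad Z_x=\sum_k\frac{c_k^2+\eta^2}{\eta(\abs{\Delta_k}+\eta)}.
\]

\begin{lemma}\label{lem:Z}
With high probability, $\sum_{x\in\V}Z_x\le N^{2\mu'-1/2+3\eps/2}$.
\end{lemma}

\begin{proof}
Work under $\Q$ and condition on all lists except the list $v_1,\dots,v_D$ of $x$. This fixes $K$. By \eqref{rank}, for each $z\in J$ the matrix $B=z\wt G(z)=(1-\wt K/z)^{-1}-P$ satisfies the assumptions of Lemma \ref{lem:wegner}(ii). Moreover $\Delta(z)=z-(dz)^{-1}\sum_{i,j}B_{v_iv_j}$.

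Hence $\Q(\abs{\Delta_k}\le s\,|\,v_i)\le N^{\eps+o(1)}s$ for all $s\ge\eta$ and all $i$. Summing over dyadic $s$ gives
\[
\E\bigl[(\abs{\Delta_k}+\eta)^{-1}\bigm|v_i\bigr]\le N^{\eps+o(1)}.
\]
Next, $c_k^2\le(D/d)\sum_i\psi_k(v_i)^2$ and $\E\,\psi_k(v_i)^2\le2\eta^2$. So each term of $Z_x$ has expectation at most $N^{-1/2+\eps+o(1)}$. There are at most $N^{\mu'+o(1)}$ terms and at most $N^{\mu'+o(1)}$ vertices $x$. Markov's inequality and Lemma \ref{lem:Q} finish the proof.
\end{proof}

The next lemma is deterministic on the events of Section \ref{sec:prel}.

\begin{lemma}\label{lem:dich}
Suppose that $Z_x\le N^{-\eps}$. There is a vector $\boldsymbol\phi$ with $\norm{\boldsymbol\phi}\le2Z_x$ such that every eigenvector $\f w$ with eigenvalue $\lambda\in J_+$ is attached to $x$ or satisfies $\abs{w_x}\le2\abs{\scal{\boldsymbol\phi}{\f w}}$.
\end{lemma}

\begin{proof}
The definition of $Z_x$ gives
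\[
\abs{\Delta_k}\ge\frac\eta{2Z_x}\ge2\eta,\qquad\sum_k\frac{c_k^2}{\abs{\Delta_k}}\le2\eta Z_x.
\]
Hence $\boldsymbol\phi=\sum_k(c_k/\Delta_k)\boldsymbol\psi_k$ has norm at most $2Z_x$. Since $\norm{\f h}^2=\alpha_x\le d$, we have $\abs\Delta,\abs{\Delta'}\le d^2$ on $J_+$. It follows that $\norm{P\f h}^2\le2d^2\eta Z_x\le N^{-1/2}$, and that
\begin{equation}\label{lip}
\abs{\Delta(\lambda)-\Delta_k}\le d^2\abs{\lambda-\lambda_k}.
\end{equation}

Put $\f w'=\f w-w_x\f 1_x$. The eigenvalue equation reads $\lambda w_x=\scal{\f h}{\f w'}$ and $(\lambda-K)\f w'=w_x\f h$. The second equation splits into
\begin{equation}\label{split}
(1-P)\f w'=w_x\wt G(\lambda)\f h,\qquad(\lambda-\lambda_k)\scal{\boldsymbol\psi_k}{\f w}=w_xc_k.
\end{equation}
The first equation then becomes $\Delta(\lambda)w_x=\sum_kc_k\scal{\boldsymbol\psi_k}{\f w}$.

Suppose that $\abs{\Delta(\lambda)}<\eta$. Then \eqref{lip} gives $\abs{\lambda-\lambda_k}\ge\abs{\Delta_k}/(2d^2)$. By \eqref{split}, $\norm{P\f w}\le2d^2\norm{\boldsymbol\phi}\le N^{-\eps/2}$, so $\f w$ is attached to $x$.

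Suppose instead that $\abs{\Delta(\lambda)}\ge\eta$. By \eqref{lip} and \eqref{split},
\[
\bigl|\Delta(\lambda)\bigl(w_x-\scal{\boldsymbol\phi}{\f w}\bigr)\bigr|=\Bigl|\sum_k\frac{c_k}{\Delta_k}\scal{\boldsymbol\psi_k}{\f w}\bigl(\Delta_k-\Delta(\lambda)\bigr)\Bigr|\le d^2\abs{w_x}\sum_k\frac{c_k^2}{\abs{\Delta_k}}\le\frac\eta2\abs{w_x}.
\]
Hence $\abs{w_x}\le2\abs{\scal{\boldsymbol\phi}{\f w}}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:res}]
Let $\mathcal O$ be an orthonormal family of eigenvectors with eigenvalues in $J_+$, none of them attached to a vertex of $\V$. If $Z_x\le N^{-\eps}$, Lemma \ref{lem:dich} and Bessel's inequality give $\sum_{\f w\in\mathcal O}w_x^2\le16Z_x^2\le Z_x$. Otherwise this sum is at most $1\le N^\eps Z_x$. By \eqref{mass},
\[
\abs{\mathcal O}\lesssim d\sum_{x\in\V}\sum_{\f w\in\mathcal O}w_x^2\le dN^\eps\sum_{x\in\V}Z_x.
\]
Lemma \ref{lem:Z} concludes the proof.
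\end{proof}

\section{Exponential decay -- proof of Proposition \ref{prop:decay}}\label{sec:decay}

We keep the notation of Section \ref{sec:res}. Let $\f w$ be attached to $x$, with eigenvalue $\lambda\in J$. Expanding the first identity in \eqref{split} gives, for $i\ge0$,
\[
\f w=w_x\f 1_x+w_x\sum_{j<i}\lambda^{-j-1}K^j(\f h-P\f h)+(\wt K/\lambda)^i(1-P)\f w'+P\f w.
\]
For $j<i$ the vector $K^j\f h$ is supported in $B_i(x)$. Also $\norm{K/\lambda}\le\sqrt d$ and $\norm{\wt K/\lambda}\le q$. Therefore
\[
\norm{\f w|_{B_i(x)^c}}\le d^{i/2}N^{-1/4}+q^i+N^{-\eps/2}.
\]
For $i\le\frac14\log N/\log d$ this is at most $2q^i$, because $q^i\ge N^{-o(1)}$. By monotonicity in $i$, we get $\norm{\f w|_{B_i(x)^c}}\le2q^{\lfloor i/8\rfloor}$ for all $i\le2\log N/\log d$. This is the last claim of \eqref{loc}.

Put $\mathcal B=B_r(x)$. Since $\norm H\,q^r=o(1)$, the vector $\f w|_{\mathcal B}$ has norm $1-o(1)$ and satisfies $\norm{(H|_{\mathcal B}-\lambda)\f w|_{\mathcal B}}=o(1)$. The ball is a tree, so multiplying by $(-1)^{\operatorname{dist}(x,\cdot)}$ reduces the matter to $\lambda>0$.

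The set $\mathcal B\setminus\{x\}$ avoids $\V$ and has size $N^{o(1)}$. By interlacing,
\[
\lambda_2(H|_{\mathcal B})\le\norm{H|_{\mathcal B\setminus\{x\}}}\le\norm X+o(1)\le\Lambda_1\le\lambda-2\vartheta.
\]
Hence $\lambda=\lambda_1(H|_{\mathcal B})+o(1)$ and $\f w=\pm\f f+o(1)$, where $\f f$ is the nonnegative Perron eigenvector of $H|_{\mathcal B}$.

The star at $x$ shows that $\lambda\ge\sqrt{\alpha_x}-o(1)$. Thus $\norm{\wt G(\lambda)\f h}\lesssim1$, and \eqref{split} gives $\abs{w_x}\gtrsim1$. For the vector $\f v(x)$ of Proposition \ref{prop:known}(iii), we deduce $\scal{\f f}{\f v(x)}\ge f_xv(x)_x\gtrsim1$. As $\f v(x)$ is an approximate eigenvector of $H|_{\mathcal B}$, this forces $\lambda_1(H|_{\mathcal B})=\Lambda(\alpha_x)+o(1)$. The spectral gap then gives $\f f=\f v(x)+o(1)$, and \eqref{loc} follows.

Any other $y\in\V$ lies outside $\mathcal B$. It has $w_y=o(1)$ and so does not satisfy \eqref{loc}. \qed

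\section{Lower bound on the tails of eigenvectors}\label{sec:spread}

From now on $d\asymp\log N$. Let $\Low=\{u:D_u<d/2\}$. For a vector $\boldsymbol\phi$, let $\phi_1^*\ge\phi_2^*\ge\cdots$ be the absolute values of its entries in decreasing order.

\begin{proposition}\label{prop:spread}
With high probability the following holds. Let $1\le\abs z\lesssim1$. Suppose that $(H-z)\boldsymbol\phi$ is supported in a set $\mathcal U$ that is disjoint from $\Low$ and contains at most two neighbours of any vertex. Then
\[
\sum_{i\le m}(\phi_i^*)^2\le N^{o(1)}\,m\,(\phi_m^*)^2\qquad(1\le m\le N/d^5).
\]
\end{proposition}

For $S\subset[N]$, let $\deg_Su$ be the number of neighbours of $u$ in $S$. Let $\operatorname{ex}(S)$ be the number of edges inside $S$ plus $\sum_{u\notin S}(\deg_Su-1)_+$.

\begin{lemma}\label{lem:exp}
There is a constant $k_0$ such that, with high probability,
\begin{enumerate}
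\item $\operatorname{ex}(S)\le4\abs S$ whenever $\abs S\le N/d^4$;
\item every connected set with at most one vertex outside $\Low$ has at most $k_0$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\abs S=m$, $p=d/N$ and $\theta=N/(md^2)\ge(N/m)^{1/2}$. Since $mp\theta\le1$, we have $\E\theta^{(\deg_Su-1)_+}\le1+(mp)^2\theta$. By independence,
\[
\E\theta^{\operatorname{ex}(S)}\le\exp\bigl(m^2p\theta+N(mp)^2\theta\bigr)\le\ee^{2m}.
\]
Hence (i) fails at size $m$ with probability at most $\binom Nm\ee^{2m}\theta^{-4m}\le(\ee^3m/N)^m$. These bounds sum to $o(1)$.

If (ii) fails, there is a tree on $k_0+1$ vertices of which $k_0$ have fewer than $d/2$ neighbours off the tree. The expected number of such trees is $O(Nd^{k_0}\ee^{-k_0d/9})$. This is $o(1)$ for large $k_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spread}]
Let $\abs S\le N/d^4$, and let $\partial$ be the set of vertices outside $S$ within distance two of $S$. Then $\abs{S\cup\partial}\lesssim d^2\abs S$, so $\norm{H|_{S\cup\partial}}\lesssim1$ by Proposition \ref{prop:known}(i).

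Call $u\notin S\cup\mathcal U$ a \emph{private} neighbour of $s\in S$ if $s$ is its only neighbour in $S$. Let $S_1$ be the set of vertices of $S\setminus\Low$ with at least $d/4$ private neighbours. At most $2\operatorname{ex}(S)$ ordered adjacent pairs $(s,u)$ with $s\in S$ have $u\in S$ or $\deg_Su\ge2$. Each vertex of $S\setminus(\Low\cup S_1)$ accounts for at least $d/4-2$ of them, so there are at most $40\abs S/d$ such vertices.

Let $S_0$ consist of these vertices and of all components of $\mathbb G|_\Low$ adjacent to them. Then $\abs{S_0}\le40k_0\abs S/d$. Put $S_2=(S\cap\Low)\setminus S_0$, so that $S\setminus S_0=S_1\cup S_2$.

For a private neighbour $u$ of $s$, the equation at $u$ reads
\[
d^{-1/2}\phi_s=z\phi_u-\bigl(H(\boldsymbol\phi|_\partial)\bigr)_u.
\]
Squaring and summing over $u$ gives $\norm{\boldsymbol\phi|_{S_1}}\lesssim\norm{\boldsymbol\phi|_\partial}$. All neighbours of $S_2$ lie in $S_1\cup S_2\cup\partial$, and $\norm{H|_{S_2}}\le k_0/\sqrt d$. Since $\abs z\ge1$, the equations on $S_2$ give $\norm{\boldsymbol\phi|_{S_2}}\lesssim\norm{\boldsymbol\phi|_{S_1\cup\partial}}$. Altogether,
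\begin{equation}\label{peel}
\norm{\boldsymbol\phi|_{S\setminus S_0}}\lesssim\norm{\boldsymbol\phi|_\partial}.
\end{equation}

Put $m_j=\lfloor d/(40k_0)\rfloor^j$ for $j\ge0$, put $m_{-1}=0$, and let $a_j^2=\sum_{m_{j-1}<i\le m_j}(\phi_i^*)^2$. Apply \eqref{peel} to the set $S$ of the $m_j$ largest entries. Then $\abs{S_0}\le m_{j-1}$ and $\abs\partial\le m_{j+3}-m_j$, so
\[
a_j\le C(a_{j+1}+a_{j+2}+a_{j+3})\qquad\text{whenever }m_j\le N/d^4.
\]
Let $l$ be minimal with $m_l\ge m$. Each of $a_{l+1},a_{l+2},a_{l+3}$ is at most $(d^4m)^{1/2}\phi_m^*$. By downward induction, $a_j\le(3C)^{l+1}(d^4m)^{1/2}\phi_m^*$ for all $j\le l$. Since $l\lesssim\log N/\log d$, the claim follows.
\end{proof}

\section{Hybridization -- proof of Theorem \ref{thm:hyb}}\label{sec:hyb}

Choose $\mu'\in(\rho,1/2)$. Then choose $\kappa$ and $\vartheta$ in Section \ref{sec:setup} so small that $[E,E+1]\subset J$ for large $N$. Put $\sigma=(1/2-\mu')/4$, let $\eps$ be small enough in terms of $\sigma$, $\rho-1/4$ and $\eps_0$, and set $\delta=N^{-1/2+3\eps}$.

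\subsection{A lower Wegner estimate}

\begin{lemma}\label{lem:lower}
With high probability, each $z\in[E,E+1]$ has an integer $D=d(\Lambda^{-1}(z)+o(1))$ with the following property. If $S_n$ denotes the sum of $n$ independent samples from $\nu_z$, then
\[
\P(\abs{S_{D-1}-y}\le\delta)\ge N^{-o(1)}\delta\qquad\text{for all }y\in[dz^2-L,dz^2].
\]
\end{lemma}

\begin{proof}
Let $\xi$ be an independent random variable such that $T\xi$ has a fixed Schwartz density with Fourier transform supported in $[-1,1]$. Put $m=\lceil d^{1/4}\rceil$ and let $p$ be the density of $S_m+\xi$. By \eqref{decay} and \eqref{decay2}, $\int_{\abs t\ge d^{3/5}}\abs{\wh p}\le d^{-2}$. So $p$ is uniformly within $d^{-2}$ of a function whose Fourier transform is supported in $[-d^{3/5},d^{3/5}]$.

Let $y_*$ maximize $p$. Since $S_m\in[0,Lm]$, we have $p(y_*)\ge1/(3Lm)$. Bernstein's inequality for band-limited functions gives $p\ge1/d$ on $\abs{y-y_*}\le d^{-3/5}/2$. In particular $\abs{y_*}\le2Lm$, by the tail bound on $\xi$.

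Put $k=\lceil8Ld^{3/5}\rceil$ and let $\abs{y-ky_*}\le2L$. In the convolution $p^{*k}(y)$, restrict $k-1$ of the variables to within $d^{-3/5}/(4k)$ of $y/k$. This gives $p^{*k}(y)\ge d^{-3k}=N^{-o(1)}$. The sum of $k$ copies of $\xi$ exceeds $\delta/2$ in absolute value with probability at most $N^{-2}$. Hence
\[
\P(\abs{S_{mk}-y}\le\delta)\ge N^{-o(1)}\delta\qquad(\abs{y-ky_*}\le L).
\]

The matrix $X$ differs from $H$ by rank $o(N)$, so it obeys the semicircle law. Hence the mean of $\nu_z$ is $z(z-\sqrt{z^2-4})/2+o(1)=z^2/\Lambda^{-1}(z)+o(1)$.

A random walk with steps of law $\nu_z$ has steps at most $L$, so it visits the interval $[dz^2-ky_*-L,\,dz^2-ky_*]$. We have $ky_*=o(d)$. By Kolmogorov's maximal inequality, with probability at least $1/2$ a visit occurs at a time $d(\Lambda^{-1}(z)+o(1))$. So for some such time $n$, the walk is in the interval at time $n$ with probability at least $1/d$. Take $D=1+mk+n$.
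\end{proof}

\subsection{Counting resonant pairs}

Consider the grid $[E,E+1/d]\cap N^{-1/2+6\eps}\Z$. By the pigeonhole principle, a single $D$ serves in Lemma \ref{lem:lower} for a subset $\mathcal Z$ of the grid with $\abs{\mathcal Z}=N^{1/2-6\eps-o(1)}$.

Let $\mathcal W\subset\V$ be the set of vertices of degree $D$, and put $n=\abs{\mathcal W}$. Then $n=N^{\rho+o(1)}$ with high probability. Indeed, for each deterministic $D=d(\Lambda^{-1}(E)+o(1))$ we have $\E n=N^{\rho+o(1)}$ by Stirling's formula. Conditioning on the edge between two vertices gives $\operatorname{Var}n\lesssim\E n+(d/N)(\E n)^2$. Now use Chebyshev's inequality and a union bound over $D$.

Next, let $z\in\mathcal Z$ and $v\notin\V\cup\Low$. The vector $\boldsymbol\phi=G(z)\f 1_v$ satisfies the assumptions of Proposition \ref{prop:spread} with $\mathcal U=\V\cup\{v\}$, by Lemma \ref{lem:graph}. The equation at $v$ gives $\phi_1^*\gtrsim d^{-1/2}$. So at least $N^{1-9\eps}$ entries of $\boldsymbol\phi$ exceed $N^{-1/2+4\eps}$ in absolute value. By \eqref{G}, only $O(N^{1-10\eps})$ entries exceed $N^{-1/2+5\eps}$. Moreover $\abs\Low=o(N)$ with high probability. We may therefore choose, $\mathcal F$-measurably, a set $\mathcal P_z\subset\V^c\times\V^c$ of $\lceil N^{2-9\eps}/4\rceil$ pairs $(v,v')$ with
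\[
N^{-1/2+4\eps}\le\abs{G(z)_{vv'}}\le N^{-1/2+5\eps}.
\]

We now work under $\Q$. Let $x\ne y\in\mathcal W$ have lists $(v_i)$ and $(v_i')$, and let $z\in\mathcal Z$. Call the triple $(x,y,z)$ \emph{resonant} if
\begin{equation}\label{resonant}
(v_1,v_1')\in\mathcal P_z,\qquad\Bigl|\sum_i\gamma_{v_i}(z)-dz^2\Bigr|\le\delta,\qquad\Bigl|\sum_i\gamma_{v_i'}(z)-dz^2\Bigr|\le\delta.
\end{equation}
The function $z\mapsto z-(dz)^{-1}\sum_i\gamma_{v_i}(z)$ has derivative at least $1$. So a given list satisfies its condition in \eqref{resonant} for at most one $z\in\mathcal Z$.

By Lemma \ref{lem:lower}, the probability $\pi$ that a given pair $(x,y)$ is resonant at some $z$ satisfies
\begin{equation}\label{pi}
\pi\ge\abs{\mathcal Z}\,N^{-9\eps-o(1)}\delta^2=N^{-1/2-9\eps-o(1)}.
\end{equation}
By Lemma \ref{lem:wegner}(i), given either list, this probability is at most $N^{o(1)}\delta$. Disjoint pairs are independent. The number of resonant triples thus has mean $n(n-1)\pi$ and variance $O(n^2\pi+N^{o(1)}n^3\pi\delta)$. As $\rho>1/4$ and $\eps$ is small, there are at least $n^2\pi/2$ resonant triples with high probability.

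\subsection{The influence of the other centres}

Put $K=H^{(\{x,y\})}$, $R(z)=(z-K)^{-1}$ and $\mathcal E=R(z)-G(z)$. Let $\lambda_k$ be the eigenvalues of $K$ outside $[-\Lambda_1,\Lambda_1]$. Call a resonant triple \emph{spoiled} in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $\sum_k\abs{z-\lambda_k}^{-1}>N^{1/2-\sigma}$.
\item Case (a) does not occur, but some entry $v$ of the two lists has $\abs{\mathcal E}_{vv}>\delta$, or $(\mathcal E^2)_{vv}>d^{-2}$, or $\abs{zG(z)_{vv}-\gamma_v(z)}>\delta$. Here $\abs{\mathcal E}=(\mathcal E^2)^{1/2}$.
\item Two of the $2D$ draws, other than the pair $(v_1,v_1')$, have values $v,v'$ with $\abs{G(z)_{vv'}}>\delta$.
\end{enumerate}

We claim that a given pair $(x,y)$ lies in a spoiled triple with probability at most $N^{-\eps}\pi$. Condition on all other lists, which fixes $K$. By Lemma \ref{lem:wegner}(i), given at most three entries of each list, the last two conditions in \eqref{resonant} hold with probability at most $N^{o(1)}\delta^2$.

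For (a), first discard the $O(N^{\mu'+o(1)})$ grid points within one grid step of some $\lambda_k$. Over the remaining points, $\sum_z\sum_k\abs{z-\lambda_k}^{-1}\le N^{1/2+\mu'}$. So (a) holds at no more than $N^{\mu'+\sigma+o(1)}=N^{1/2-3\sigma+o(1)}$ points. Its contribution is at most $N^{1/2-3\sigma+o(1)}\delta^2$.

For (b), write $\mathcal E=[R(z)-(z-\wt K)^{-1}]+[(z-\wt K)^{-1}-G(z)]$. By \eqref{rank}, $\norm{\mathcal E}_1\le2N^{1/2-\sigma}$. Also $\norm{zG(z)-M(z)}_1\le2L$. By Markov's inequality, a fraction $O(N^{-\sigma})$ of the vertices $v$ have one of the listed properties. The contribution is at most $\abs{\mathcal Z}N^{-\sigma+o(1)}\delta^2$.

For (c), condition on $(v_1,v_1')\in\mathcal P_z$. One of the two draws is still uniform, so $\abs{G(z)_{vv'}}>\delta$ has probability $O(N^{-1}\delta^{-2})=O(N^{-6\eps})$. The contribution is at most $\abs{\mathcal Z}N^{-15\eps+o(1)}\delta^2$.

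Comparison with \eqref{pi} proves the claim. By Markov's inequality, with high probability at least $n^2\pi/3\ge N^{2\rho-1/2-10\eps}$ resonant triples are not spoiled. With high probability, moreover, no list has a repetition.

\subsection{The two-level system}

Fix a resonant triple that is not spoiled, and define the $2\times2$ matrix
\[
W(\zeta)=\zeta-\bigl(\scal{\f h_a}{R(\zeta)\f h_{a'}}\bigr)_{a,a'\in\{x,y\}}.
\]
Using $\abs{\mathcal E_{vv'}}^2\le\abs{\mathcal E}_{vv}\abs{\mathcal E}_{v'v'}$, we find that $W_{xx}(z)$ and $W_{yy}(z)$ are $O(d\delta)$, and that
\[
\tau=\abs{W_{xy}(z)}=d^{-1}\abs{G(z)_{v_1v_1'}}+O(d\delta).
\]
Thus $d\delta\ll\tau\le N^{-1/2+5\eps}$. We also have $\norm{R(z)\f h_a}\lesssim1$ for $a\in\{x,y\}$, and $z$ has distance at least $N^{-1/2+\sigma}\gg\tau$ from the spectrum of $K$. Hence, for $\abs{\zeta-z}\le2\tau$, we get $\norm{R(\zeta)\f h_a}\lesssim1$ and $1\le W'(\zeta)\le C$ in the sense of matrices.

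The smaller eigenvalue of $W(z)$ is $-(1+o(1))\tau$. It therefore vanishes at some $\zeta$ with $c\tau\le\zeta-z\le2\tau$. At this point $W_{xx}(\zeta)\asymp W_{yy}(\zeta)\asymp\tau$, so the kernel of $W(\zeta)$ is one-dimensional. A vector $(w_x,w_y)$ in it satisfies $W_{xx}(\zeta)w_x^2=W_{yy}(\zeta)w_y^2$.

By Schur's complement formula, $\zeta$ is a simple eigenvalue of $H$, with eigenvector
\[
\f w=\sum_{a\in\{x,y\}}w_a\bigl(\f 1_a+R(\zeta)\f h_a\bigr).
\]
After normalization, $\min\{\abs{w_x},\abs{w_y}\}\ge c$.

The eigenvalue $\zeta$ determines $z$, since $2\tau$ is smaller than the grid step. Its eigenvector has at most $c^{-2}$ entries of size at least $c$. So each eigenvalue arises from $O(1)$ triples. Lemma \ref{lem:Q} transfers the conclusion to $\P$, and Lemma \ref{lem:graph} shows that $x$ and $y$ are at distance at least $r$. \qed

\section{Partial delocalization -- proof of Theorem \ref{thm:deloc}}\label{sec:deloc}

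Fix a small $\eps>0$. For $\zeta=E+\ii\eta$, let $\mathcal N(E,\eta)$ be the number of eigenvalues in $[E-\eta,E+\eta]$. Put $R=(H-\zeta)^{-1}$, $R^{(x)}=(H^{(x)}-\zeta)^{-1}$, and
\[
Y_x=\im R_{xx},\qquad\Sigma_x=\scal{\f h_x}{R^{(x)}\f h_x},\qquad\Gamma_x=\im\Sigma_x.
\]
Schur's formula $R_{xx}=-(\zeta+\Sigma_x)^{-1}$ gives
\begin{equation}\label{Y}
\Gamma_x\abs{\zeta+\Sigma_x}^{-2}\le Y_x\le1/\Gamma_x.
\end{equation}
We bound $\Gamma_x$ from below using a Gaussian representation of quadratic forms, as in \cite{BG}. We then conclude by an induction on $\eta$ in the manner of \cite{ESY}.

\subsection{Lower bound on the level width}

\begin{lemma}\label{lem:width}
With high probability the following holds for all $E,\eta\in N^{-1}\Z$ with $2\le\abs E\lesssim1$ and $0<\eta\le1$, and for all integers $k\in[N^\eps,N\eta]$. If $\mathcal N(E,\eta)\ge k$ and $\norm R_1\le Nd^2$, then
\[
\Gamma_x\ge N^{-\eps/2}\frac k{N\eta}\qquad\text{for all }x\notin\Low.
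\]
\end{lemma}

\begin{proof}
For $0\le j\le6$ put
\[
s_j=d^{-25j}N^{-\eps/4}\frac k{N\eta},\qquad\Psi_j=\frac1N\sum_v\bigl(1-\ee^{-Y_v/s_j}\bigr).
\]
Let $\Psi_j^{(x)}$ be the same quantity for $H^{(x)}$. Changing the edges at one vertex changes $R$ by at most $4/\eta$ in trace norm. It therefore changes each $\Psi_j$, and also $\norm R_1/N$, by at most $N^{-\eps/2}$.

Define $p_0=d^{-5}/5$ and $p_{j+1}=1-\ee^{-p_jd/3}-d^{-6}$. Then $p_j\asymp d^{j-5}$ for $j\le5$, and $p_6\ge1-2d^{-6}$. We shall show that $\Psi_j\ge p_j$ for all $j\le6$.

\emph{Step 1: $\Psi_0\ge p_0$.} Let $m=\lfloor N/d^5\rfloor$, and let $\f w$ be an eigenvector with eigenvalue in $[E-\eta,E+\eta]$. Proposition \ref{prop:spread} gives $1\le N^{1+o(1)}(w_m^*)^2$. So $\norm{\f w|_{S^c}}^2\ge N^{-o(1)}$ whenever $\abs S\le m/2$. Summing over $k$ orthonormal eigenvectors gives $\sum_{v\notin S}Y_v\ge N^{-o(1)}k/\eta$. Hence more than $m/2$ vertices have $Y_v\ge s_0$, and $\Psi_0\ge p_0$.

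\emph{Step 2: the Laplace transform of $\Gamma_x$.} Condition on $H^{(x)}$ and on $D_x=D\le10\log N$. Let $\f g$ be a centred Gaussian vector with covariance $2s_j^{-1}\im R^{(x)}$. Then
\[
\ee^{-d\Gamma_x/s_j}=\E_{\f g}\exp\Bigl(\ii\sum_{v\sim x}g_v\Bigr).
\]
If the neighbours were drawn with replacement, its expectation would be $\E_{\f g}\varphi^D$, where $\varphi=(N-1)^{-1}\sum_{v\ne x}\ee^{\ii g_v}$.

The mean of $\varphi$ is $1-\Psi_j^{(x)}+O(1/N)$. As a function of a standard Gaussian vector, $\varphi$ has Lipschitz constant $O((N\eta s_j)^{-1/2})$, which is at most $N^{-\eps/4}$. The draws are distinct with probability $1-O(D^2/N)$. Gaussian concentration therefore yields
\begin{equation}\label{laplace}
\E\bigl[\ee^{-d\Gamma_x/s_j}\bigm|H^{(x)},D_x=D\bigr]\le(1+N^{-1/2})\bigl(1-\Psi_j^{(x)}+N^{-\eps/5}\bigr)^D+\exp(-N^{\eps/11}).
\end{equation}

\emph{Step 3: from $\Psi_j$ to $\Psi_{j+1}$.} Suppose that $\Psi_j^{(x)}\ge p_j-d^{-7}$ and $\norm{R^{(x)}}_1\le2Nd^2$. With probability $1-\ee^{-cd}$ we have $D_x\in[d/2,2d]$. In that case
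\[
\abs{\Sigma_x}\le2\sum_{v\sim x}\bigl(\abs{H^{(x)}-\zeta}^{-1}\bigr)_{vv},
\]
and the right-hand side has conditional mean $O(d^3)$. So $\abs{\zeta+\Sigma_x}\le d^{12}$ except with probability $O(d^{-9})$, and then \eqref{Y} gives $Y_x/s_{j+1}\ge d\Gamma_x/s_j$. With \eqref{laplace} we obtain
\begin{equation}\label{boost}
\E\bigl[1-\ee^{-Y_x/s_{j+1}}\bigm|H^{(x)}\bigr]\ge1-\ee^{-p_jd/3}-d^{-8}\ge p_{j+1}+2d^{-7}.
\end{equation}

Let $\mathcal A_0$ be the set of graphs with $\norm R_1\le Nd^2$, $\Psi_j\ge p_j$ and $\Psi_{j+1}<p_{j+1}$. Let $\mathcal A_l$ be the set of graphs obtained from one in $\mathcal A_0$ by changing the edges at no more than $l$ vertices. Let $\mathcal A_l^x$ be the set of graphs that agree away from $x$ with one in $\mathcal A_l$. The event $\mathcal A_l^x$ depends only on $H^{(x)}$, and $\mathcal A_l\subset\mathcal A_l^x\subset\mathcal A_{l+1}$.

For $l\le N^{\eps/4}$, the bound \eqref{boost} holds on $\mathcal A_l^x$, while $\Psi_{j+1}\le p_{j+1}+d^{-7}$ on $\mathcal A_{l+1}$. Therefore
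\[
(p_{j+1}+2d^{-7})\,\P(\mathcal A_l)\le\frac1N\sum_x\E\bigl[(1-\ee^{-Y_x/s_{j+1}});\,\mathcal A_l^x\bigr]\le(p_{j+1}+d^{-7})\,\P(\mathcal A_{l+1}).
\]
Iterating gives $\P(\mathcal A_0)\le\exp(-cd^{-7}N^{\eps/4})$. There are polynomially many choices of $(E,\eta,k,j)$. So with high probability the assumptions of the lemma imply $\Psi_6\ge p_6$, and hence $\Psi_6^{(x)}\ge1-3d^{-6}$ for all $x$.

\emph{Step 4: conclusion.} By \eqref{laplace} and Markov's inequality,
\[
\P\bigl(\Psi_6^{(x)}\ge1-3d^{-6},\ d/2\le D_x\le10\log N,\ d\Gamma_x\le s_6\bigr)\lesssim(4d^{-6})^{d/2}.
\]
This is smaller than any power of $N$. A union bound concludes the proof, since $s_6/d\ge N^{-\eps/2}k/(N\eta)$.
\end{proof}

\subsection{Conclusion of the proof}

Let $E\in N^{-1}\Z$ with $2+\kappa/2\le\abs E\lesssim1$, and consider the dyadic values $\eta=2^j/N\ge N^{2\eps-1}$. We claim that
\begin{equation}\label{dos}
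\mathcal N(E,\eta)\le4N\eta/\kappa,\qquad\norm R_1\le Nd^2.
\end{equation}
We argue by downward induction on $\eta$, the case $\eta\ge\kappa/4$ being trivial. If the first bound holds for all larger dyadic values, a dyadic decomposition gives $\norm R_1\lesssim N\log N$. This is the second bound.

Suppose that the first bound fails at $\eta<\kappa/4$. Put $\V'=\{x:\alpha_x\ge2+\kappa/4\}$. With high probability $\abs{\V'}\le N^{1-c}$, by Chernoff's bound and Markov's inequality. We have $\Lambda(2+\kappa/4)\le2+\kappa/8$. Proposition \ref{prop:known}(ii), with $\mu=1$ and $\kappa/4$ in place of $\kappa$, and the proof of \eqref{mass} show that $\norm{\f w|_{\V'}}^2\gtrsim1/d$ for all eigenvectors with eigenvalue in $[E-\eta,E+\eta]$. Lemma \ref{lem:width} with $k=\lfloor N\eta\rfloor$ and \eqref{Y} then give
\[
\frac Nd\lesssim\frac{\mathcal N(E,\eta)}{d\eta}\lesssim\sum_{x\in\V'}Y_x\le2N^{1-c+\eps/2}.
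\]
This is false for $\eps<c$. Hence \eqref{dos} holds.

Now take $\eps<\min\{\eps_0,(1-\beta)/3\}$ and the dyadic $\eta\in(N^{-\beta}/2,N^{-\beta}]$. The nontrivial eigenvalues are bounded. So those with $\abs\lambda\ge2+\kappa$ are covered by $O(N^\beta)$ intervals $[E-\eta,E+\eta]$ with $E\in\eta\Z$. The intervals with fewer than $k=\lceil N^\eps\rceil$ eigenvalues contain $O(N^{\beta+\eps})$ eigenvalues in total.

Let $\f w$ be an eigenvector with eigenvalue in any other interval. By \eqref{Y}, \eqref{dos} and Lemma \ref{lem:width},
\[
w_x^2\le2\eta Y_x\le2\eta/\Gamma_x\le2N^{1-2\beta-\eps/2}\qquad(x\notin\Low).
\]
A vertex of $\Low$ has fewer than $d/2$ neighbours, at most $k_0$ of which lie in $\Low$. The eigenvalue equation and $\abs\lambda\ge2$ thus give $\max_{x\in\Low}\abs{w_x}\le\sqrt d\,\max_{x\notin\Low}\abs{w_x}$. Hence $\norm{\f w}_\infty^2\le N^{1-2\beta}$. \qed

\end{document}
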